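\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,microtype}
\usepackage[margin=30mm]{geometry}
\usepackage[dvipsnames]{xcolor}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\defn}[1]{\textcolor{Maroon}{\emph{#1}}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\emptyset}{\varnothing}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\title{\bf The Clustered Hadwiger Theorem\\ with Lists and Polynomial Clustering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dujmovi\'c, Esperet, Morin and Wood proved that $K_h$-minor-free graphs can be coloured with $h-1$ colours so that the size of each monochromatic component is bounded by some function of $h$. We strengthen their theorem in two ways at once: the colours may be chosen from arbitrary lists of size $h-1$, and the components have only $O(h^9\log^4h)$ vertices. Likewise, $K_{s,t}$-minor-free graphs can be coloured from lists of size $s+1$ with components of size polynomial in $t$, for fixed $s$. Neither list size can be lowered. Both results follow from one theorem, which also determines the clustered choice number of every minor-closed class, confirming the value predicted by Dvo\v{r}\'ak and Norin. The proof is elementary. In particular, it does not use the Graph Minor Structure Theorem.
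\end{abstract}

\section{Introduction}

\subsection{Hadwiger's Conjecture and List Colouring}

In 1943, Hadwiger~\cite{Hadwiger} conjectured that $h-1$ colours suffice to properly colour any graph with no $K_h$ minor.\footnote{Graphs are finite and simple, and logarithms are in base $2$.} A recent preprint~\cite{OpenAI1} gives counterexamples for large $h$, while Norin and Steiner~\cite{NS} proved that $O(h)$ colours suffice.

A \defn{$k$-list-assignment} $L$ of a graph gives each vertex $v$ a set $L(v)$ of $k$ colours, and an \defn{$L$-colouring} picks one colour from $L(v)$ for each $v$. The list version of Hadwiger's Conjecture already fails for planar graphs~\cite{Voigt}. To properly colour all $K_h$-minor-free graphs, lists of size $(2-o(1))h$ are needed~\cite{Steiner}, and lists of size $O(h)$ are enough~\cite{OpenAI2}.

\subsection{Clustered Colouring}

Hadwiger's bound becomes correct if small monochromatic components are tolerated. A \defn{monochromatic component} of a colouring is a maximal connected set of vertices of one colour. The colouring has \defn{clustering} $c$ if none of these has more than $c$ vertices. A graph is \defn{$k$-choosable with clustering $c$} if it has an $L$-colouring with clustering $c$ for every $k$-list-assignment $L$. See~\cite{Survey} for a survey.

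Kawarabayashi and Mohar~\cite{KM} showed that $K_h$-minor-free graphs are $\lceil 31h/2\rceil$-choosable with bounded clustering. For ordinary colouring, the number of colours was then lowered in a series of papers including~\cite{EKKOS,LO,vdHW,DN,LW2,LW3}, until Dujmovi\'c, Esperet, Morin and Wood~\cite{DEMW} reached the optimal value $h-1$. Their theorem leaves two questions.

The first is how large the clustering must be. The proof in~\cite{DEMW} rests on the Graph Minor Structure Theorem and states no explicit bound. Its lemmas for graphs of bounded treewidth already give clustering exponential in the treewidth. To our knowledge, the fewest colours known to allow clustering polynomial in $h$ was $2h-2$, due to van den Heuvel and Wood~\cite{vdHW}.

The second is whether the theorem holds for lists. Dvo\v{r}\'ak and Norin~\cite{DN} proved that it does for $h\le9$, and for graphs of bounded treewidth. In 2017 they announced the general case for a sequel, which as far as we know has not appeared.

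We prove the list version with polynomial clustering.

\begin{thm}\label{Kh}
For every $h\ge3$, every $K_h$-minor-free graph is $(h-1)$-choosable with clustering $O(h^9\log^4h)$.
\end{thm}

Throughout, the constants implied by $O(\cdot)$ are absolute. Graphs with Colin de Verdi\`ere parameter at most $\mu$ have no $K_{\mu+2}$ minor~\cite{CdV}, so they are $(\mu+1)$-choosable with clustering polynomial in $\mu$.

\subsection{Complete Bipartite Minors}

Improving on a result of Liu and Wood~\cite{LW2}, it was shown in~\cite{DEMW} that $s+1$ colours give bounded clustering in $K_{s,t}$-minor-free graphs. This result can be strengthened in the same way.

\begin{thm}\label{Kst}
For all $t\ge s\ge1$, every $K_{s,t}$-minor-free graph is $(s+1)$-choosable with clustering $O((s!)^7t^{16})$.
\end{thm}

\subsection{All Minor-Closed Classes}

The \defn{clustered choice number} of a class $\GG$ is the least $k$ such that, for some $c$, all graphs in $\GG$ are $k$-choosable with clustering $c$. Let $G_1\oplus G_2$ consist of disjoint copies of $G_1$ and $G_2$ and all edges between them. Let $I_k$ be the edgeless graph on $k$ vertices, and let $P_m$ be the path on $m$ vertices.

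\begin{thm}\label{Classes}
Let $\GG$ be a minor-closed class and let $k\ge1$. The clustered choice number of $\GG$ is at most $k$ if and only if, for some $m$, neither $K_{k,m}$ nor $I_{k-1}\oplus P_m$ is in $\GG$.
\end{thm}

Dvo\v{r}\'ak and Norin~\cite{DN} proved the `only if' direction, and the `if' direction for classes of bounded treewidth. Theorem~\ref{Classes} is the list-colouring consequence of their Conjecture~4. That conjecture makes a stronger assertion about `islands', which we do not prove; see Section~\ref{Open}.

\subsection{The General Theorem}

Following~\cite{ISW,DEMW}, let $\JJ_{s,t}:=\{K_s\oplus T: T\text{ is a tree on $t$ vertices}\}$, and call a graph \defn{$\JJ_{s,t}$-minor-free} if none of its minors lies in $\JJ_{s,t}$. The main theorem of~\cite{DEMW} says that such graphs are $(s+1)$-colourable with clustering bounded in terms of $s$ and $t$. Earlier work of Illingworth, Scott and Wood~\cite{ISW} implies the same with clustering depending also on the treewidth. All the results above follow from the next theorem.

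\begin{thm}\label{Jst}
For all $s\ge1$ and $t\ge2$, every $\JJ_{s,t}$-minor-free graph is $(s+1)$-choosable with clustering $c$, where, writing $h:=s+t$,
\[
c=O(h^9\log^4h)\ \text{ if $t=2$,}\qquad c=O((s!)^7h^{16})\ \text{ in general.}
\]
\end{thm}

\subsection{Lower Bounds}

The list sizes in Theorem~\ref{Kh}, and in Theorem~\ref{Kst} for $t\ge3$, cannot be lowered, even when all lists are equal and any bounded clustering is allowed~\cite{EKKOS,vdHW}. Also, $K_{s+t-1}$ has no $K_{s,t}$ minor, and each of its $(s+1)$-colourings has a monochromatic component of size at least $(s+t-1)/(s+1)$. So for fixed $s$, the optimal clustering in Theorem~\ref{Kst} is $t^{\Theta(1)}$.

\subsection{Proof Outline}

Call a partial colouring \emph{safe} if every uncoloured vertex has a colour in its list that appears on none of its neighbours. We take a smallest counterexample $G$, and then a smallest set $X\subseteq V(G)$ that is not coloured in full by any safe partial colouring with small clustering. Each minimal choice gives a structural property, and the two properties turn out to be incompatible.

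The first property is that no set $S$ contains a moderate number of vertices of $X$ while having fewer neighbours than that. Otherwise we replace $S\cap X$ by $N(S)$, colour this smaller set, and then colour $S\cap X$ greedily (Lemma~\ref{Extend}).

For the second, take any $R\subseteq V(G)\setminus X$ and $v\in R$. Colour $G-v$, erase the colours in $R$, and restore them only where safety requires. This process must eventually leave $v$ with no available colour. Every restored vertex sees $s+1$ different monochromatic components, and there are few such vertices per component (Lemma~\ref{Rainbow}). So the restored set grows exponentially around $v$ until it runs into $N(R)$. It follows that $R$ is covered by a few balls of small radius (Lemma~\ref{Cover}).

Such covers allow us to run the separator argument of Alon, Seymour and Thomas~\cite{AST} as if the number of vertices were nearly proportional to $|X|$ (Lemma~\ref{Separator}). Repeated separation then yields a set $S$ that the first property forbids.

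Safe colourings are related to the islands of Esperet and Ochem~\cite{EO}, and the restoring process is a variant of the bootstrap percolation studied in~\cite{DN}. Those notions count the neighbours of a vertex. We count the colours on its neighbours, which supplies the disjoint connected sets needed to build minors.

\subsection{Notation}

For $S\subseteq V(G)$, let $N_G(S)$ be the set of vertices outside $S$ with a neighbour in $S$. We omit the subscript when the graph is clear. The set $S$ is \defn{connected} if $G[S]$ is. A \defn{$K_k$-model} is a family of $k$ disjoint, pairwise adjacent connected sets, called \defn{branch sets}.

From now on, fix $s\ge1$ and $t\ge2$, and let $h:=s+t$. Every $\JJ_{s,t}$-minor-free graph is $K_h$-minor-free. By the theorem of Kostochka~\cite{Kostochka} and Thomason~\cite{Thomason}, there is an integer $d=O(h\sqrt{\log h})$ such that
\begin{equation}\label{density}
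|E(H)|\le d\,|V(H)|\quad\text{for every $K_h$-minor-free graph $H$.}
\end{equation}
We take $d\ge h$, and define
\[
\gamma:=\begin{cases}5d&\text{if }t=2,\\ 3h(d+s!\,t)^2&\text{if }t\ge3,\end{cases}
\qquad\text{and}\qquad C:=2d\gamma .
\]
Apart from \eqref{density}, the only outside result used in the proof of Theorem~\ref{Jst} is Menger's Theorem.

\section{Counting Lemmas}

This section bounds the number of vertices that see $s+1$ members of a family of disjoint connected sets. The first two lemmas are needed only when $t\ge3$. The first adapts a contraction argument of Mader~\cite{Mader}.

\begin{lem}\label{Cliques}
Let $k\ge1$, and let $\cA$ be a multiset of more than $(k-1)!\,t\,|V(H)|$ cliques of size $k$ in a graph $H$. Then $H$ has a $K_k$-model such that more than $t$ members of $\cA$ meet all of its branch sets.
\end{lem}

\begin{proof}
We use induction on $|V(H)|$. The case $k=1$ is the pigeonhole principle, so let $k\ge2$. If some edge lies in at most $(k-1)!\,t$ members of $\cA$, then discard those members, contract the edge, and apply induction.

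Otherwise, let $x$ be a vertex of some member of $\cA$, and let $\cA_x$ be the multiset of the sets $A\setminus\{x\}$ with $x\in A\in\cA$. Each of the $\deg(x)\ge1$ neighbours of $x$ is in more than $(k-1)!\,t$ members of $\cA_x$. Hence $|\cA_x|>(k-2)!\,t\deg(x)$. Apply induction to $\cA_x$ in the subgraph induced by the neighbours of $x$, and add $\{x\}$ as a branch set.
\end{proof}

The next proof spends connected sets to create edges, a device also used in~\cite{EKKOS,OOW}.

\begin{lem}\label{Disjoint}
Let $G$ be a $\JJ_{s,t}$-minor-free graph and let $Y\subseteq V(G)$. If $Q_1,\dots,Q_n$ are disjoint connected sets in $G-Y$, each with at least $s+1$ neighbours in $Y$, then $n\le(d+s!\,t)|Y|$.
\end{lem}

\begin{proof}
Choose $A_i\subseteq N(Q_i)\cap Y$ of size $s+1$. Start with the edgeless graph $H$ on $Y$. For $i=1,\dots,n$ in turn, if $A_i$ is not a clique of $H$, then add one missing edge inside $A_i$ and call $Q_i$ \emph{spent}. Contracting each spent set into an end of its edge exhibits $H$ as a minor of $G$ and leaves the unspent sets intact. By \eqref{density}, at most $d|Y|$ sets are spent.

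If more than $s!\,t|Y|$ sets are unspent, then Lemma~\ref{Cliques} gives a $K_{s+1}$-model in $H$ and $t-1$ unspent sets adjacent to all of its branch sets. Thus $K_{s+1}\oplus I_{t-1}=K_s\oplus K_{1,t-1}\in\JJ_{s,t}$ is a minor of $G$, a contradiction.
\end{proof}

Within a single connected set, $s$ neighbours are enough.

\begin{lem}\label{Connected}
Let $G$ be a $\JJ_{s,t}$-minor-free graph, let $Y\subseteq V(G)$, and let $Q$ be a connected set in $G-Y$. Then at most $\gamma|Y|$ vertices of $Q$ have $s$ or more neighbours in $Y$.
\end{lem}

\begin{proof}
Suppose that there are $n\ge1$ such vertices. Partition $Q$ into $n$ connected sets, each containing one of them, and contract these sets. After deleting vertices and edges, we may assume that $T:=G-Y$ is a tree on $n$ vertices, and that $Y_u:=N(u)\cap Y$ has size exactly $s$ for each $u\in V(T)$.

\medskip\noindent\textbf{Case A.} $t=2$.
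Here $G$ has no $K_{s+2}$ minor. We remove leaves from $T$ by minor operations, maintaining that for each $u\in V(T)$, either $|Y_u|=s$ or $Y_u$ contains a clique of size $s$. No step will decrease
\[
\Phi:=4\,|E(G[Y])|+\sum_{u\in V(T)}(|Y_u|-s+1).
\]
Initially $\Phi\ge n$. When $T$ has one vertex, $\Phi\le4d|Y|+|Y|\le\gamma|Y|$ by \eqref{density}. So it suffices to describe one step. Let $u$ be a leaf of $T$ with neighbour $p$ in $T$, and let $k:=|Y_u|-s$.

Suppose that $Y_u$ is a clique. Since $G$ contains no $K_{s+2}$, we have $k=0$ and $Y_u\not\subseteq Y_p$. Contract $u$ into $p$. This removes a term $1$ from $\Phi$ and enlarges $Y_p$, which now contains a clique of size $s$.

Now suppose that $Y_u$ is not a clique. We claim that some $y\in Y_u$ has at least $(k+1)/4$ non-neighbours in $Y_u\setminus\{y\}$. This is clear if $k=0$. If $k\ge1$, then let $A\subseteq Y_u$ be a clique of size $s$, and let $B:=Y_u\setminus A$. If $B$ is connected, then some $y\in A$ is adjacent to none of the $k$ vertices of $B$, since otherwise $B$, $\{u\}$ and the vertices of $A$ form a $K_{s+2}$-model. If $B$ is not connected, then any $y$ in a smallest component of $G[B]$ has at least $k/2$ non-neighbours in $B$. This proves the claim. Delete the edge $up$ and contract $u$ into $y$. This removes a term $k+1$ from $\Phi$ and adds at least $(k+1)/4$ edges to $G[Y]$.

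\medskip\noindent\textbf{Case B.} $t\ge3$.
Let $\beta:=d+s!\,t$. Every subtree of $T$ on $h$ vertices has at least $s+1$ neighbours in $Y$. Otherwise all its vertices have the same $s$ neighbours in $Y$. Keeping a subtree on $t$ of its vertices and contracting the other $s$ into distinct neighbours in $Y$ would then give a minor in $\JJ_{s,t}$.

Root $T$ and start with $P:=\emptyset$. While at least $h$ vertices remain, choose a deepest vertex with at least $h$ remaining descendants (counting itself), add it to $P$, and remove these descendants. By Lemma~\ref{Disjoint}, $|P|\le\beta|Y|$. Each component of $T-P$ has fewer than $h$ vertices, so we are done if $P=\emptyset$. Otherwise each such component has at least $s+1$ neighbours in $Y\cup P$. Applying Lemma~\ref{Disjoint} again,
\[
n\le|P|+h\beta(|Y|+|P|)\le3h\beta^2|Y|=\gamma|Y|.\qedhere
\]
\end{proof}

\begin{lem}\label{Rainbow}
Let $\TT$ be a family of disjoint connected sets in a $\JJ_{s,t}$-minor-free graph. Then at most $C|\TT|$ vertices of $\bigcup\TT$ have neighbours in $s+1$ or more members of $\TT$.
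\end{lem}

\begin{proof}
Suppose that $Q\in\TT$ is adjacent to $n_Q$ other members of $\TT$. Contract each of those members to a vertex. Lemma~\ref{Connected} shows that $Q$ contains at most $\gamma n_Q$ of the vertices being counted. By \eqref{density}, $\sum_Q n_Q\le2d|\TT|$.
\end{proof}

\section{Separator Lemmas}

An \defn{$(r,w)$-cover} of a graph $H$ consists of vertices $v_1,\dots,v_n$ and integers $r_1,\dots,r_n\in[0,r]$ such that $\sum_i(2r_i+1)\le w$, and each vertex of $H$ is at distance at most $r_i$ from $v_i$ for some $i$. We think of it as a family of balls. In a minor-free graph with such a cover, distant sets can be separated cheaply, however many vertices the graph has.

\begin{lem}\label{Paths}
Let $r\ge1$ be an integer, and let $H$ be a $K_h$-minor-free graph with an $(r,w)$-cover. Let $A,B\subseteq V(H)$ be at distance at least $\ell$, where $\ell\ge36dr$. Then $H$ has at most $576\,drw/\ell$ disjoint $A$--$B$ paths.
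\end{lem}

\begin{proof}
Let $P_1,\dots,P_m$ be disjoint $A$--$B$ paths, with $m\ge1$. Delete the components of $H$ that contain none of them. Each remaining component has diameter at least $2r$, so each vertex $u$ is an end of a shortest path $Q_u$ of length $r$.

Let $M$ be a maximal set of vertices at pairwise distance greater than $4r$. The paths $Q_u$ with $u\in M$ are at pairwise distance greater than $2r$. So a ball of radius $r_i\le r$ meets at most one of them, in at most $2r_i+1$ vertices. Hence $r|M|\le w$. By the maximality of $M$, there is a spanning forest $F$ of $H$ whose trees are rooted at the vertices of $M$, such that the path $F_v$ from any vertex $v$ to its root has length at most $4r$.

Let $k:=\lceil\ell/(9r)\rceil\ge4d$. On each $P_i$, \emph{mark} one vertex at distance exactly $9rj$ from $A$ in $H$, for each $j\in\{0,\dots,k-1\}$. Marked vertices on the same path are more than $8r$ apart, so they have different roots.

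Select each $P_i$ independently with probability $p:=1/(8r)$, and let $m'$ be the number of selected paths. A marked vertex $v$ of $P_i$ is \emph{good} if $P_i$ is selected and no other selected path meets $F_v$. At most $4r$ other paths meet $F_v$, so $v$ is good with probability at least $p/2$.

Form a minor $H'$ of $H$ on at most $m'+|M|$ vertices by contracting the following sets and deleting everything else: each selected path, and each component of $F$ minus the selected paths that contains a root. Let $v$ be a good vertex of $P_i$, with root $u$. There are at most $|M|$ good vertices for which $u\in V(P_i)$. For any other good vertex, following $F_v$ from $u$ until it first meets $P_i$ gives an edge of $H'$ between the component containing $u$ and $P_i$. Different good vertices give different edges. By \eqref{density}, there are at most $|M|+d(m'+|M|)$ good vertices. Taking expectations,
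\[
\tfrac12mkp\le2d|M|+dmp\le2d|M|+\tfrac14mkp.
\]
Therefore $m\le64\,dr|M|/k\le64\,dw/k\le576\,drw/\ell$.
\end{proof}

The next proof follows Alon, Seymour and Thomas~\cite{AST}, with Lemma~\ref{Paths} replacing the step in which they count vertices.

\begin{lem}\label{Separator}
Let $r,\ell\ge1$ be integers with $\ell\ge36dr$ and $h\ell^2\ge576\,drw$. Let $H$ be a $K_h$-minor-free graph such that $H[R]$ has an $(r,w)$-cover for every $R\subseteq V(H)$ with $|N_H(R)|\le h^2\ell$. Then for every $X\subseteq V(H)$, there is a set $Z$ of at most $2h^2\ell$ vertices such that each component of $H-Z$ contains at most $|X|/2$ vertices of $X$.
\end{lem}

\begin{proof}
Suppose not. Call a set \emph{big} if it contains more than $|X|/2$ vertices of $X$. Consider a big connected set $R$ and a $K_k$-model $B_1,\dots,B_k$ in $H-R$ such that
\[
N(R)\subseteq B_1\cup\dots\cup B_k\qquad\text{and}\qquad|N(R)\cap B_i|\le h\ell\ \text{ for each }i.
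\]
A big component of $H$ is an example, with $k=0$. Choose $R$ as small as possible. Discarding branch sets if necessary, we may assume that each $A_i:=N(B_i)\cap R$ is non-empty.

Since $k<h$, we have $|N(R)|\le h^2\ell$. For any $Z\subseteq R$ with $|Z|\le h^2\ell$, the graph $H-(N(R)\cup Z)$ therefore has a big component. This component meets $R$, so it is a component of $H[R\setminus Z]$. Let $D_i$ be the set of vertices at distance at least $\ell$ from $A_i$ in $H[R]$.

First suppose that some $v\in R$ lies in no $D_i$. Let $B_{k+1}$ consist of $v$ and a shortest path in $H[R]$ from $v$ to each $A_i$. Then $|B_{k+1}|\le h\ell$. The big component of $H[R\setminus B_{k+1}]$, with the model $B_1,\dots,B_{k+1}$, contradicts the choice of $R$.

So $R=D_1\cup\dots\cup D_k$. Let $Z_i\subseteq R$ be a smallest set meeting all $A_i$--$D_i$ paths in $H[R]$. By Lemma~\ref{Paths} and Menger's Theorem, $|Z_i|\le576\,drw/\ell\le h\ell$. Hence $H[R\setminus\bigcup_jZ_j]$ has a big component, and it meets some $D_i$. For this $i$, let $R'$ be the vertex set of the component of $H[R\setminus Z_i]$ that contains it. Since $R'$ meets $D_i$, it is disjoint from $A_i$. Thus $R'\ne R$ and
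\[
N(R')\subseteq(N(R)\setminus B_i)\cup Z_i.
\]
By the minimality of $Z_i$, each $z\in Z_i$ is joined to $A_i$ by a path in $H[R]$ with no other vertex in $Z_i$. These paths avoid $R'$. Add them all to $B_i$. The resulting model and $R'$ contradict the choice of $R$.
\end{proof}

\section{Partial Colouring Lemmas}

In this section, $G$ is a $\JJ_{s,t}$-minor-free graph with an $(s+1)$-list-assignment $L$. A \defn{partial colouring} is an $L$-colouring of an induced subgraph of $G$. A colour is \defn{free} at an uncoloured vertex $v$ if it belongs to $L(v)$ and appears on no neighbour of $v$. A partial colouring is \defn{safe} if every uncoloured vertex has a free colour. A set $X\subseteq V(G)$ is \defn{$c$-feasible} if some safe partial colouring with clustering $c$ colours every vertex of $X$. The empty set is $c$-feasible, and $V(G)$ is $c$-feasible exactly when $G$ has an $L$-colouring with clustering $c$.

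\subsection{Greedy Extension}

\begin{lem}\label{Extend}
Let $X,S\subseteq V(G)$, and let $c\ge\gamma(|N(S)|+|S\cap X|)$. If $(X\setminus S)\cup N(S)$ is $c$-feasible, then so is $X$.
\end{lem}

\begin{proof}
Take a safe partial colouring with clustering $c$ that colours $(X\setminus S)\cup N(S)$. Uncolour every monochromatic component contained in $S$. The result is safe, since the former colour of each newly uncoloured vertex is free at that vertex. Let $U:=N(S)\cup(S\cap X)$. Now every monochromatic component that meets $S\cup N(S)$ contains a vertex of $U$. We colour the rest of $S\cap X$ while preserving this property, safety, and clustering $c$.

Let $x\in S\cap X$ be uncoloured, and let $\alpha$ be free at $x$. Let $W$ be the set of uncoloured vertices whose only free colour is $\alpha$. Let $Q$ be the vertex set of the component of $G[W\cup\{x\}]$ containing $x$. Since $N(S)$ is coloured, $Q\subseteq S$. Give colour $\alpha$ to all of $Q$.

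As $\alpha$ was free throughout $Q$, this creates one new monochromatic component, which contains $x\in U$, and changes no other. An uncoloured vertex with a neighbour in $Q$ is not in $W$, so it still has a free colour. Hence the new colouring is safe.

Finally, $Q$ is adjacent to at most $|U|-1$ other monochromatic components. Each vertex of $Q\setminus\{x\}$ has neighbours of $s$ colours other than $\alpha$, and so is adjacent to at least $s$ of these components. Contracting them and applying Lemma~\ref{Connected} gives $|Q|\le1+\gamma(|U|-1)\le c$.
\end{proof}

\subsection{Covers in a Minimal Counterexample}

\begin{lem}\label{Cover}
Suppose that $G-v$ has an $L$-colouring with clustering $c$ for every $v\in V(G)$, and that $X\subseteq V(G)$ is not $c$-feasible. Let $R\subseteq V(G)\setminus X$, and let $y\ge\max\{1,|N(R)|\}$. Then $G[R]$ has a $(4C\log(2Cy),\,10Cy)$-cover.
\end{lem}

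\begin{proof}
Let $Y:=N(R)$. For each $v\in R$, we construct a set $W_v\subseteq R$ as follows. Let $\varphi$ be an $L$-colouring of $G-v$ with clustering $c$. Start with the restriction of $\varphi$ to $G-R$. While some uncoloured vertex $u\ne v$ has no free colour, give it the colour $\varphi(u)$. The resulting partial colouring has clustering $c$ and colours $X$, so it is not safe. Thus $v$ has no free colour. Give $v$ any colour in $L(v)$, and let $W_v$ be the set of coloured vertices in $R$.

Just before a vertex $u\in W_v$ was coloured, all $s+1$ colours of $L(u)$ appeared on its neighbours in $W_v\cup Y$. Choose one of these earlier neighbours with the same colour as $u$, and call it the \emph{parent} of $u$.

For $I\subseteq W_v$, let $\partial_vI:=N(I)\cap W_v$. Let $F_v(I)$ be the graph on $I\cup\partial_vI\cup Y$ whose edges join each vertex of $I$ to its parent. Since parents are coloured earlier, $F_v(I)$ is a forest, and each of its trees contains exactly one vertex of $\partial_vI\cup Y$, its \emph{root}. Each tree is monochromatic. So each vertex of $I$ has neighbours (in $G$) in trees with $s+1$ different roots.

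Now let $v_1,\dots,v_n\in R$ and $I_i\subseteq W_{v_i}$, and suppose that the sets $I_i\cup\partial_{v_i}I_i$ are pairwise disjoint. The forests $F_{v_i}(I_i)$ then meet only at roots in $Y$. So their union is a forest in which each tree has exactly one root. By Lemma~\ref{Rainbow} applied to its trees,
\begin{equation}\label{volume}
\sum_{i=1}^n|I_i|\le C\Big(y+\sum_{i=1}^n|\partial_{v_i}I_i|\Big).
\end{equation}
In particular, taking $n=1$ and $I_1=W_v$ shows that $|W_v|\le Cy$.

For $j\ge1$, let $B_v(j)$ be the set of vertices at distance less than $j$ from $v$ in $G[W_v]$. So $B_v(j+1)=B_v(j)\cup\partial_vB_v(j)$. Let $\rho(v)$ be the least $j\ge1$ such that $|\partial_vB_v(j)|\le|B_v(j)|/(2C)$, and let $I(v):=B_v(\rho(v))$. Each earlier step enlarges the ball by a factor greater than $1+1/(2C)$. Hence $|I(v)|\ge\rho(v)$ and
\[
Cy\ge|I(v)|\ge\big(1+\tfrac1{2C}\big)^{\rho(v)-1}\ge2^{(\rho(v)-1)/(2C)},
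\]
which gives $\rho(v)\le2C\log(2Cy)$.

Go through the vertices $v\in R$ in non-increasing order of $\rho(v)$, and keep $v$ if $I(v)\cup\partial_vI(v)$ is disjoint from the corresponding sets of all vertices kept so far. Let $v_1,\dots,v_n$ be the kept vertices. By \eqref{volume} and the definition of $\rho$, we have $\sum_i|I(v_i)|\le Cy+\frac12\sum_i|I(v_i)|$. Thus
\[
\sum_i\rho(v_i)\le\sum_i|I(v_i)|\le2Cy.
\]
For each $v\in R$, the set $I(v)\cup\partial_vI(v)$ meets the corresponding set of some $v_i$ with $\rho(v_i)\ge\rho(v)$. So $v$ is at distance at most $r_i:=2\rho(v_i)$ from $v_i$ in $G[R]$. Since $r_i\le4C\log(2Cy)$ and $\sum_i(2r_i+1)\le5\sum_i\rho(v_i)\le10Cy$, this is the required cover.
\end{proof}

\section{Proofs of the Main Results}

We now combine the lemmas. The choice of $S$ below is a form of the repeated separation of Lipton and Tarjan~\cite{LT}, in which only vertices of $X$ carry weight.

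\begin{proof}[Proof of Theorem~\ref{Jst}]
Let $a$ be the least positive integer such that
\begin{equation}\label{defa}
a\ge10^{10}h^3dC^2\log(4Ca),
\end{equation}
and let $c:=8\gamma a$. Since $h\le d\le C$, we have $a=O(h^3dC^2\log C)$, and so
\[
c=O(h^3d^3\gamma^3\log\gamma).
\]
If $t=2$, then $\gamma=5d$ and $c=O(h^9\log^4h)$. In general, $\gamma\le12h(s!)^2d^2$, so $\log\gamma=O(s!\log h)$ and $c=O((s!)^7h^6d^9\log h)=O((s!)^7h^{16})$.

Suppose that some $\JJ_{s,t}$-minor-free graph $G$ with an $(s+1)$-list-assignment $L$ has no $L$-colouring with clustering $c$. Choose $G$ with as few vertices as possible. Let $X\subseteq V(G)$ be a smallest set that is not $c$-feasible, so $X\ne\emptyset$. Then
\begin{equation}\label{nosmall}
\text{no set $S\subseteq V(G)$ satisfies }|N_G(S)|<|S\cap X|\le4a.
\end{equation}
Indeed, for such an $S$, the set $(X\setminus S)\cup N_G(S)$ is smaller than $X$ and hence $c$-feasible, contrary to Lemma~\ref{Extend}. Taking $S=V(G)$ in \eqref{nosmall} shows that $|X|>4a$.

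Let $g(z):=\frac12a^{1/3}z^{2/3}$, and note that $g(z)\le z/2$ for $z\ge a$. Choose a minimal set $S\subseteq V(G)$ such that
\begin{equation}\label{defS}
|S\cap X|\ge a\qquad\text{and}\qquad|N_G(S)|\le g(|S\cap X|).
\end{equation}
This is possible since $V(G)$ satisfies \eqref{defS}. Let $x:=|S\cap X|$. By \eqref{nosmall}, $x>4a$. We apply Lemma~\ref{Separator} to $H:=G[S\cup N_G(S)]$ and the set $S\cap X$, with
\[
r:=\lceil4C\log(4Cx)\rceil,\qquad w:=21Cx,\qquad\ell:=\lfloor g(x)/(40h^2)\rfloor.
\]

First we check the numerical hypotheses. Since $z^{-1/3}\log z$ is decreasing for $z\ge21$,
\[
r\le5C\log(4Cx)\le5C(x/a)^{1/3}\log(4Ca).
\]
Together with \eqref{defa}, this gives
\[
g(x)\ge\frac{g(x)^2}{x}=\frac a4\Big(\frac xa\Big)^{1/3}\ge5\cdot10^8h^3dCr.
\]
Hence $\ell\ge g(x)/(80h^2)\ge36dr$, and
\[
h\ell^2\ge\frac{g(x)^2}{6400\,h^3}\ge78125\,dCrx\ge576\,drw.
\]

Next we check that the covers exist. Let $R\subseteq V(H)$ satisfy $|N_H(R)|\le h^2\ell$, and let $R_0:=(R\cap S)\setminus X$. The set $R\setminus R_0$ lies in $N_G(S)\cup(S\cap X)$, so it has at most $3x/2$ vertices. Since $R_0\subseteq S$, we have $N_G(R_0)\subseteq N_H(R)\cup(R\setminus R_0)$. As $h^2\ell\le x/2$, it follows that $|N_G(R_0)|\le2x$. By the choice of $G$, Lemma~\ref{Cover} applies with $y=2x$ and gives an $(r,20Cx)$-cover of $G[R_0]$. Adding a ball of radius $0$ at each vertex of $R\setminus R_0$ gives an $(r,w)$-cover of $H[R]$.

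So there is a set $Z\subseteq V(H)$ with $|Z|\le g(x)/20\le x/40$ such that each component of $H-Z$ contains at most $x/2$ vertices of $S\cap X$. Group these components into two sets $V_1,V_2$, each containing at most $2x/3$ vertices of $S\cap X$. Let $S_i:=V_i\cap S$ and $x_i:=|S_i\cap X|$. Then $x_1+x_2\ge39x/40$, so $a<x/4\le x_i\le2x/3$ for $i\in\{1,2\}$. Since $N_G(S_i)\subseteq Z\cup(N_G(S)\cap V_i)$,
\[
|N_G(S_1)|+|N_G(S_2)|\le|N_G(S)|+2|Z|\le\tfrac{11}{10}\,g(x).
\]
On the other hand, $g(x_i)=(x_i/x)^{2/3}g(x)\ge(3/2)^{1/3}(x_i/x)\,g(x)$, and so
\[
g(x_1)+g(x_2)\ge\big(\tfrac32\big)^{1/3}\cdot\tfrac{39}{40}\,g(x)>\tfrac{11}{10}\,g(x).
\]
Thus $S_1$ or $S_2$ satisfies \eqref{defS}. Both are proper subsets of $S$, which contradicts the choice of $S$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{Kh} and~\ref{Kst}]
The only graph in $\JJ_{h-2,2}$ is $K_h$, so Theorem~\ref{Kh} is the case $t=2$ of Theorem~\ref{Jst}. Theorem~\ref{Kst} follows because every graph in $\JJ_{s,\max\{t,2\}}$ contains $K_{s,t}$.
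\end{proof}

\begin{proof}[Proof of Theorem~\ref{Classes}]
Dvo\v{r}\'ak and Norin~\cite[Lemma~5]{DN} showed that for all $k$ and $c$, there is an $m$ such that neither $K_{k,m}$ nor $I_{k-1}\oplus P_m$ is $k$-choosable with clustering $c$. This gives the `only if' direction.

Conversely, suppose that neither graph is in $\GG$, where we may assume that $m\ge2$. A tree on at least $m^2$ vertices has $P_m$ or $K_{1,m}$ as a minor. If $k=1$, it follows that all components of graphs in $\GG$ have fewer than $m^2$ vertices, and we are done. If $k\ge2$, it follows that every graph in $\JJ_{k-1,m^2}$ has $I_{k-1}\oplus P_m$ or $K_{k,m}$ as a minor. So the graphs in $\GG$ are $\JJ_{k-1,m^2}$-minor-free, and Theorem~\ref{Jst} applies.
\end{proof}

\section{Open Problems}\label{Open}

We do not expect the exponent $9$ in Theorem~\ref{Kh} to be optimal. Clustering $1$ is impossible in general~\cite{Voigt,OpenAI1}, but we know no lower bound that grows with $h$. Does linear, or even constant, clustering suffice? We also do not know whether the clustering in Theorem~\ref{Kst} can be polynomial in both $s$ and $t$.

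Dvo\v{r}\'ak and Norin~\cite[Conjecture~4]{DN} conjectured that, under the condition in Theorem~\ref{Classes}, every non-empty graph in $\GG$ has a non-empty vertex set of bounded size in which each vertex has fewer than $k$ neighbours outside the set. Our argument does not produce such a set, so it leaves this conjecture open.

Finally, the colourings in~\cite{DEMW} can be found in polynomial time for fixed $h$. Lemma~\ref{Cover} uses a colouring of $G-v$ for many vertices $v$, so the proof above does not directly give an efficient algorithm.

\end{document}
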